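\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\expt}{\mathbb{E}}
\newcommand{\prob}{\mathrm{Pr}}
\newcommand{\eul}{\mathrm{e}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}
\title{Hypergraph recoloring with a third color}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s and Lov\'asz suggested in 1975 that a $k$-graph needs about $k2^k$ edges to fail to be two colorable.
For a fixed number $r\geq 3$ of colors, the best published lower bound on the analogous quantity $m(k,r)$ has order $(k/\ln k)^{1-1/r}r^{k-1}$.
We reach the linear factor up to logarithms: $m(k,r)=\Omega\big(k\,r^{k-1}/(\ln k)^{6/r}\big)$ for every $r\geq 3$.
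We then drop the assumption of uniformity.
For every $r\geq 3$, a hypergraph whose edges have size at least $k$ is $r$-colorable whenever $\sum_e r^{1-|e|}$ is at most a small constant times $k/\ln^4 k$.
The best published bound of this kind, proved for two colors, is logarithmic in $k$.
Both proofs analyze simple recoloring procedures.
They rest on the fact that, with three colors, the set of vertices which cannot join one color class is independent of the way the other two classes are split.
\end{abstract}

\maketitle

\section{Introduction}

Let $m(k,r)$ be the least number of edges in a $k$-graph (a $k$-uniform hypergraph) which has no proper coloring with $r$ colors.
The arguments of Erd\H{o}s \cite{Erd63,Erd64} give
\[
  r^{k-1}\leq m(k,r)=O(k^2r^k\ln r),
\]
so for fixed $r$ only a polynomial factor is in question.
For two colors, Erd\H{o}s and Lov\'asz \cite{EL75} suggested that this factor is linear.
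Recoloring arguments gave the factor $k^{1/3-o(1)}$ (Beck \cite{Beck78}) and later $\sqrt{k/\ln k}$ (Radhakrishnan and Srinivasan \cite{RS00}).
Building on the greedy coloring of Pluh\'ar \cite{Plu09}, Cherkashin and Kozik \cite{CK15} extended the latter bound to
\begin{equation}\label{eq:CK}
  m(k,r)=\Omega\Big(\big(k/\ln k\big)^{1-1/r}\,r^{k-1}\Big).
\end{equation}
We refer to the survey \cite{RC20} for further history.

Erd\H{o}s and Lov\'asz also asked about hypergraphs in which all edges have size \emph{at least} $k$.
The number of edges is then replaced by the expected number of monochromatic edges in a random coloring, $\sum_e r^{1-|e|}$.
For two colors, Beck \cite{Beck78} proved that this sum must tend to infinity with $k$ if no proper coloring exists.
Duraj, Gutowski and Kozik \cite{DGK18} showed that it must be $\Omega(\ln k)$.
The best upper bound comes from the uniform case and is quadratic in $k$ (see \cite{RK26} for a recent account).
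We are not aware of a published polynomial lower bound for any fixed number of colors.

Our starting point is the study of random $k$-graphs by Duraj, Kozik and Shabanov \cite{DKS21}, from which we take two ingredients.
The first goes back to Erd\H{o}s: in a balanced coloring of $n$ vertices, an edge is monochromatic less often than under independent choices, by a factor $\exp(-\Theta(k^2/n))$.
The second is their procedure, which repairs monochromatic edges by recoloring \emph{safe} vertices, those whose recoloring creates no new monochromatic edge.
It works for random $k$-graphs on $k^2/2$ vertices with a number of edges of order $k\ln k\cdot 2^k$, which corresponds to the algorithmic barrier of \cite{ACO08}.

Together these suggest an argument for arbitrary $k$-graphs.
If a random coloring has about $q$ monochromatic edges, then about $qk$ vertices are unsafe.
For $q$ well below $k$, a \emph{fixed} set of that size is nearly balanced and much smaller than $k^2$, so it should not contain a large part of any monochromatic edge.
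With two colors the set of unsafe vertices is far from fixed, because it is determined by the same random choices as the monochromatic edges.
With three colors this difficulty disappears.
The set of vertices which cannot join a class $A$ depends on $A$ alone, and the split of the remaining vertices into $B$ and $C$ is still uniformly random.
Most of our work goes into showing that this independence survives the recoloring.
The third color is essential to the method, and we prove nothing about $r=2$.

\section{Main results}

Hypergraphs are finite, with vertex set $V$ of size $n$.
Asymptotic notation refers to $k\to\infty$, and all implicit constants are absolute.
The class of color $j$ in a coloring is denoted by $V_j$.
For a vector $\xi\in[0,\infty)^V$ we write $\xi(X)=\sum_{v\in X}\xi(v)$, and $\|\xi\|$ is its Euclidean norm.

A \emph{pointed edge} is a pair $(e,v)$, where $e$ is an edge and $v\in e$.
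We call $v$ its \emph{head} and $e-v=e\setminus\{v\}$ its \emph{tail}.
A pointed edge \emph{has color $j$} if its tail lies in $V_j$.
Its head may have any color.

\subsection{Uniform hypergraphs}

\begin{theorem}\label{thm:uniform}
There is an absolute constant $\alpha>0$ such that for all $k\geq 2$ and $r\geq 3$,
\[
  m(k,r)\geq \alpha\,\frac{k}{(\ln k)^{6/r}}\;r^{k-1}.
\]
\end{theorem}

For three colors this replaces the factor $(k/\ln k)^{2/3}$ in \eqref{eq:CK} by $k/\ln^2k$.
For $r\geq\ln\ln k$ it gives $m(k,r)=\Omega(k\,r^{k-1})$, with no logarithmic loss.
We have not tried to optimize the dependence on $r$.
For $r>k$ the bound $\Omega(r^k k/\ln k)$ of Akolzin and Shabanov \cite{AS16} is stronger.

\subsection{Non-uniform hypergraphs}

\begin{theorem}\label{thm:nonuniform}
There is an absolute constant $\alpha>0$ such that the following holds for all $k\geq 2$ and $r\geq 3$.
If all edges of a hypergraph $H$ have size at least $k$ and
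\[
  \sum_{e} r^{1-|e|}\leq \alpha\,\frac{k}{\ln^4k},
\]
then $H$ is $r$-colorable.
A proper coloring can be found in expected time polynomial in $r$ and the size of $H$.
\end{theorem}

No upper bound on the sizes of the edges is assumed.
The new difficulty is that large edges can make every vertex of a small edge unsafe.
We therefore allow a recoloring to create larger monochromatic edges, and we control the resulting cascades by counting them backwards in time.
Such counting is in the spirit of Moser and Tardos \cite{MT10} and of Achlioptas and Iliopoulos \cite{AI16}.
In their setting the branching is limited by an assumption on degrees.
Here it is limited by the third color.

For bounded $k$ both theorems hold with a small enough $\alpha$, since a random coloring is then proper with probability at least $1/2$.
From now on $k$ is large.

\section{Proof of Theorem \ref{thm:uniform}}

The main part of the proof is the case of three colors.

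\begin{prop}\label{prop:three}
There is $\alpha_0>0$ such that, for large $k$ and $q=\alpha_0k/\ln^2k$, every $k$-graph with at most $q3^k$ edges is $3$-colorable.
\end{prop}

In both theorems, the third color is exploited through the following observation.

\begin{observation}\label{obs:balance}
Color $V$ uniformly at random with $r\geq3$ colors, and let $j,i,i'$ be distinct colors.
Let $\xi\in[0,\infty)^V$ be determined by $V_j$ and satisfy $\|\xi\|^2\leq b$.
Fix $y>0$ and put
\[
  \Delta(X)=\xi(X\cap V_i)-\xi(X\cap V_{i'}),\qquad \eta=\exp\big(-y^2/(8b)\big).
\]
Call the coloring \emph{balanced} if $\Delta(V)\leq y/2$.
\begin{enumerate}[label=(\alph*)]
\item The coloring is balanced with probability at least $1-\eta$.
\item Fix a set $X$ and condition on $V_j$ and on the colors of the vertices of $X$.
If $\Delta(X)\geq y$, then the coloring is balanced with conditional probability at most $\eta$.
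\end{enumerate}
\end{observation}

\begin{proof}
Given $V_j$, the contributions of the vertices $v$ to $\Delta(V)$ are independent, symmetric and bounded by $\xi(v)$ in absolute value.
Apply Hoeffding's inequality to $\Delta(V)$ for (a), and to $\Delta(V\setminus X)$ for (b).
\end{proof}

\subsection{Procedure}

For $X\subseteq V$ let $d_X(v)$ be the number of edges $e\ni v$ with $e-v\subseteq X$.
This number is nondecreasing in $X$ and does not depend on whether $v\in X$.
Put $\lambda=\lceil 8\ln k\rceil$.

Let $\sigma$ be a uniformly random coloring with classes $A,B,C$.
The procedure builds a set $S\subseteq B$ of vertices to be moved to $A$, starting from $S=\emptyset$.
At any moment, an edge is \emph{open} if it lies in $B\setminus S$, and a vertex $v\in B\setminus S$ is \emph{safe} if $d_{A\cup S}(v)=0$.

\begin{description}
\item[Phase 1] Repeat $\lfloor\lambda n/k\rfloor$ times: pick $v\in V$ uniformly at random, and add it to $S$ if it is a safe vertex of $B\setminus S$ with $d_{B\setminus S}(v)>\lambda$.
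\item[Phase 2] Call $v$ \emph{light} if $d_{B\setminus S}(v)\leq\lambda$ at the end of Phase 1.
Go through the edges in uniformly random order.
If the current edge is open, add to $S$ a uniformly random light safe vertex of it.
If an open current edge has fewer than $k/4$ such vertices, stop and fail instead.
\end{description}

After a successful run, $B\setminus S$ contains no edge.
Moreover every edge inside $A\cup S$ lies in $A$, since otherwise the last of its vertices to be added would have been unsafe.
We run the procedure three times on the same $\sigma$: from $B$ to $A$, from $C$ to $B$, and from $A$ to $C$.
If all runs succeed, performing all the moves at once gives a proper coloring.
It therefore suffices to show that one run fails with probability at most $0.02+o(1)$.

\subsection{Analysis}

A \emph{jam} occurs if at some moment an open edge has at least $k/4$ unsafe vertices.

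\begin{observation}\label{obs:nojam}
The probability that the procedure fails without a jam is $o(1)$.
\end{observation}

\begin{proof}
In that case some edge is open after Phase 1 and has more than $k/2$ vertices which are not light.
The degrees $d_{B\setminus S}$ only decrease, so in every step of Phase 1 this edge had at least $k/4$ vertices which would have been added if picked.
A given edge of $B$ stays open under these circumstances with probability at most $(1-k/(4n))^{\lfloor\lambda n/k\rfloor}=O(k^{-2})$.
The expected number of edges in $B$ is at most $q$.
\end{proof}

Define
\[
  \phi_X(v)=\frac4k\min\{d_X(v),\lambda\}.
\]

\begin{observation}\label{obs:spread}
Fix $\sigma$ and distinct $u_1,\dots,u_d\in B$.
The probability that these vertices are added to $S$, in this order, is at most
\[
  \frac{2^d}{d!}\prod_{a=1}^d\phi_{B\setminus\{u_1,\dots,u_a\}}(u_a).
\]
In particular $\prob[D\subseteq S\mid\sigma]\leq(8\lambda/k)^{|D|}$ for every $D\subseteq B$.
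\end{observation}

\begin{proof}
Write $d_a=d_{B\setminus\{u_1,\dots,u_a\}}(u_a)$.
Suppose that exactly $u_1,\dots,u_t$ are added in Phase 1.
This requires $d_a>\lambda$ for $a\leq t$, and has probability at most $\binom{\lfloor\lambda n/k\rfloor}{t}n^{-t}\leq(\lambda/k)^t/t!$.

Condition on Phase 1.
Each $u_a$ with $a>t$ must be light, and must be chosen by an edge which is open at that moment.
There are at most $\min\{d_a,\lambda\}$ candidates for this edge, and different vertices need different edges.
The selected edges come in the right order with probability $1/(d-t)!$, and each of them picks the prescribed vertex with conditional probability at most $4/k$.
Finally, $\sum_t 1/(t!\,(d-t)!)=2^d/d!$.
\end{proof}

From now on $S$ denotes the final set.
The next proposition lets us treat vertices moved to $A$ as if they had been there from the start.
Let $\sigma^F$ be the coloring obtained from $\sigma$ by putting all vertices of $F$ into $A$.

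\begin{prop}\label{prop:switch}
For every set $F\subseteq V$, every $\ell\geq0$ and every nonnegative function $G$ of a coloring,
\[
  \expt\Big[\ind[F\subseteq A\cup S,\ \phi_B(F)\leq\ell]\;G(\sigma^F)\Big]
  \leq \eul^{2\ell}\;\expt\Big[\ind[F\subseteq A]\;G(\sigma)\Big].
\]
\end{prop}

\begin{proof}
A coloring $\sigma$ with $F\subseteq A\cup B$ is determined by $\sigma^F$ and $D=F\cap B$, and all colorings are equally likely.
Fix $\sigma^F$ and let $B'=B\setminus D$ be its second class.
By Observation \ref{obs:spread}, the sum of $\prob[D\subseteq S\mid\sigma]$ over all $D\subseteq F$ with $\phi_{B'\cup D}(F)\leq\ell$ is at most
\[
  \sum_{d\geq0}\frac{2^d}{d!}\sum_{u_1,\dots,u_d}\ \prod_{a=1}^d\phi_{B'\cup\{u_{a+1},\dots,u_d\}}(u_a).
\]
The inner sum is over sequences of distinct vertices of $F$ with $\phi_{B'\cup\{u_1,\dots,u_d\}}(F)\leq\ell$.
By monotonicity, such a sequence satisfies $\phi_{B'\cup\{u_{a+1},\dots,u_d\}}(F)\leq\ell$ for every $a$.
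Summing over $u_1$, then over $u_2$, and so on, we bound the inner sum by $\ell^d$.
The total is at most $\eul^{2\ell}$.
\end{proof}

A \emph{blocker} is a pointed edge $(f,v)$ with $f-v\subseteq A\cup S$.
Put $L=300\,\eul^2qk$.

\begin{observation}\label{obs:blockers}
With probability at least $0.98-o(1)$ there are at most $L$ blockers, and each of them satisfies $\phi_B(f-v)\leq1$.
\end{observation}

\begin{proof}
We have $\expt\sum_v d_B(v)\leq 3qk$ and $\|\phi_B\|^2\leq 16\lambda k^{-2}\sum_vd_B(v)$.
Hence $\|\phi_B\|^2\leq b=4800\lambda q/k$ with probability at least $0.99$.
Let $\xi=\phi_B$ if this holds, and $\xi=0$ otherwise.
We apply Observation \ref{obs:balance} with $(V_j,V_i,V_{i'})=(B,A,C)$ and $y=1/2$.
Since $b=O(\alpha_0/\ln k)$, we can choose $\alpha_0$ so that $\eta\leq k^{-70}$.

We bound the expected number of blockers with $\xi(f-v)>1$, counted only when the coloring is balanced.
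Fix $(f,v)$ and $D\subseteq f-v$.
The probability that $D\subseteq B$ and the rest of the tail lies in $A$ is $3^{1-k}$.
If $|D|\leq k/(8\lambda)$ then $\xi(D)\leq1/2$, so $\xi(f-v)>1$ implies $\Delta(f-v)\geq y$.
By Observations \ref{obs:balance}(b) and \ref{obs:spread}, the expected number in question is at most
\[
  3qk\Big(\eta\,\eul^{8\lambda}+\sum_{d>k/(8\lambda)}\frac{(8\lambda)^d}{d!}\Big)=o(1).
\]
The coloring is unbalanced with probability $o(1)$.
So all blockers satisfy $\phi_B(f-v)\leq1$ with probability at least $0.99-o(1)$.

By Proposition \ref{prop:switch} with $F=f-v$, $\ell=1$ and $G=1$, the expected number of blockers with $\phi_B(f-v)\leq1$ is at most $3\eul^2qk$.
Markov's inequality completes the proof.
\end{proof}

\begin{observation}\label{obs:jam}
A jam occurs with probability at most $0.02+o(1)$.
\end{observation}

\begin{proof}
Let $\Gamma(X)=\{v:d_X(v)\geq1\}$.
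Call a coloring \emph{sparse} if $|\Gamma(A)|\leq L$ and $B$ contains at most $k$ edges.
Put $\ell=\lceil2\ln k\rceil$.
Consider an edge $e$ together with a sequence of pointed edges $(f_1,v_1),\dots,(f_\ell,v_\ell)$ whose heads lie in $e$, repetitions allowed.
Let $F=\bigcup_a(f_a-v_a)$, and for colorings with $F\subseteq A$ let
\[
  G=\ind[\text{the coloring is sparse and }e\subseteq B]\prod_{a=1}^{\ell}\frac1{d_A(v_a)}.
\]
Let $Y$ be the sum of $\ind[F\subseteq A\cup S,\ \phi_B(F)\leq\ell]\,G(\sigma^F)$ over all such choices.

Suppose that the conclusion of Observation \ref{obs:blockers} holds and that $B$ contains at most $k$ edges.
The latter fails with probability at most $q/k=o(1)$.
Suppose that $e$ causes a jam at a moment when the current set is $S'$.
Take unsafe vertices $v_1,\dots,v_\ell\in e$ and any edges $f_a\ni v_a$ with $f_a-v_a\subseteq A\cup S'$.
Then $F$ is disjoint from $e$, we have $\phi_B(F)\leq\ell$, and $\sigma^F$ is sparse.
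There are $d_{A\cup S'}(v_a)\geq d_{A\cup F}(v_a)$ choices of $f_a$.
Each sequence $v_1,\dots,v_\ell$ therefore contributes at least $1$, and $Y\geq(k/4)^\ell$.

On the other hand, Proposition \ref{prop:switch} gives
\[
  \expt Y\leq\eul^{2\ell}\;\expt\Big[\ind[\sigma\text{ is sparse}]\sum_{e\subseteq B}|e\cap\Gamma(A)|^\ell\Big].
\]
Apply Observation \ref{obs:balance} with $(V_j,V_i,V_{i'})=(A,B,C)$, $y=k/100$ and $b=L$.
Here $\xi$ is the indicator vector of $\Gamma(A)$ if $|\Gamma(A)|\leq L$, and $\xi=0$ otherwise.
Now $\eta=\exp(-\Omega(\ln^2k))$.
The expected number of edges $e\subseteq B$ with $|e\cap\Gamma(A)|\geq y$, counted only for sparse colorings, is at most $k\eta+q\eta$.
The first term accounts for unbalanced colorings and the second for balanced ones.
Therefore
\[
  \frac{\expt Y}{(k/4)^\ell}\leq k\Big(\frac{\eul^2}{25}\Big)^\ell+2k\eta\,(4\eul^2)^\ell=o(1).\qedhere
\]
\end{proof}

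Observations \ref{obs:nojam} and \ref{obs:jam} prove Proposition \ref{prop:three}.

\subsection{More colors}

We remove color classes one at a time.
The count below is that of the greedy coloring in \cite{Plu09,CK15}.
A recursion for the $k$-th root of the number of edges was also used by Cherkashin and Petrov \cite{CP20}.

\begin{observation}\label{obs:peel}
Let $0<p\leq1/3$.
Every $k$-graph with at most $m$ edges has a set of vertices which contains no edge and whose complement contains at most $m(1-p)^k(1+3mp^k/k)$ edges.
\end{observation}

\begin{proof}
Give the vertices independent uniform labels in $[0,1]$.
Let $I$ consist of the vertices with label at most $p$ which are not the last vertex of any edge.
Clearly $I$ contains no edge.
If $e$ is disjoint from $I$, then either all its labels exceed $p$, or its first vertex has label $t\leq p$ and is the last vertex of an edge $f$.
In the second case $|e\cap f|=1$.
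Since $(t(1-t))'\geq1/3$ on $[0,p]$,
\[
  \prob[e\cap I=\emptyset]\leq(1-p)^k+m\int_0^p\big(t(1-t)\big)^{k-1}dt\leq(1-p)^k\Big(1+\frac{3mp^k}{k}\Big).\qedhere
\]
\end{proof}

Let $\beta=\min\{\alpha_0,1/(6\eul)\}$.
Define $x_r=y_1+\dots+y_r$, where
\[
  y_j^k=\frac{\beta k}{j\ln^2k}\quad\text{for }j\leq3,\qquad y_j^k=\frac{\beta k}{j}\quad\text{for }j\geq4.
\]
We claim that for $r\geq3$ every $k$-graph with at most $x_r^k$ edges is $r$-colorable.
For $r=3$ this follows from Proposition \ref{prop:three}.
For $r\geq4$ take $p=(1+1/k)y_r/x_r$.
Since $y_j\geq(\ln k)^{-2/k}y_r$ for $j\leq3$, we have $p\leq1/3$ for large $k$.
Also $x_{r-1}/y_r\leq\sum_{j<r}\sqrt{r/j}\leq2r$.
After using one color on the set from Observation \ref{obs:peel}, we are left with at most
\[
  \Big(x_{r-1}-\frac{y_r}{k}\Big)^k\Big(1+\frac{3\eul\beta}{r}\Big)\leq x_{r-1}^k\exp\Big(-\frac1{2r}+\frac{3\eul\beta}{r}\Big)\leq x_{r-1}^k
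\]
edges, and the claim follows by induction.
By the inequality of arithmetic and geometric means,
\[
  x_r^k\geq r^k\,\beta k\,(r!)^{-1/r}(\ln k)^{-6/r}\geq\beta k\,r^{k-1}(\ln k)^{-6/r}.
\]
This proves Theorem \ref{thm:uniform}.

\section{Algorithmic coloring of non-uniform hypergraphs}

We deduce Theorem \ref{thm:nonuniform} from the following statement.

\begin{prop}\label{prop:nonuniform}
There is $\alpha_1>0$ such that the following holds for large $k$, for $Q=\alpha_1k/\ln^4k$ and for $r\in\{3,4,5\}$.
If all edges have size at least $k$ and $q=\sum_er^{1-|e|}\leq\alpha_1Q$, then the procedure below finds a proper $r$-coloring with probability at least $1/2$.
\end{prop}

Indeed, write any $r\geq3$ as a sum of numbers $r_b\in\{3,4,5\}$, and put each vertex independently into part $b$ with probability $r_b/r$.
Let $q_b$ be the sum of $r_b^{1-|e|}$ over the edges inside part $b$.
Then $\expt\sum_bq_b=\sum_er^{1-|e|}$.
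If $\alpha\leq\alpha_1^2/2$, then with probability at least $1/2$ the proposition applies to every part, and we color the parts with disjoint palettes.
Each random step can be checked and repeated until it succeeds.

\subsection{Procedure}

Colors are elements of $\mathbb{Z}_r$.
Fix an order of the edges which is nondecreasing in size, and put
\[
  s(e)=\big(|e|/k\big)^{1/8},\qquad h(e)=\frac{\ln|e|}{\ln k}.
\]
In the uniform case both equal $1$.
In general, for large $k$,
\begin{equation}\label{eq:sh}
  s(e)\geq\eul^{5h(e)-5}\geq\eul^{h(e)-1}\geq h(e)\geq1.
\end{equation}
Let $T=\lceil C_0\ln k\rceil$, where $C_0$ is an absolute constant fixed at the end of the proof, independently of $\alpha_1$.

Start with a uniformly random coloring $\sigma$.
For $t=1,\dots,Tn$ do the following.
\begin{enumerate}
\item Pick $u_t\in V$ and $x_t\in(0,1]$ uniformly and independently.
Let $j$ be the current color of $u_t$.
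\item If $u_t$ lies in no monochromatic edge, do nothing.
Otherwise let $e$ be the first such edge.
\item Change the color of $u_t$ to $j+1$, provided that $x_t\leq s(e)/|e|$ and that $u_t$ is not the head of a pointed edge of color $j+1$ and size at most $2|e|$.
\end{enumerate}
A move may create monochromatic edges, but they are more than twice as large as the edge that caused it.

\subsection{Paths}

For a coloring $\tau$, a color $j$ and $p\in\{2,3\}$, put
\[
  \phi^\tau_{j,p}(v)=\frac{s(e)^p}{|e|},\qquad
  \Psi_j(\tau)=\sum_{(f,u)\text{ of color }j}\frac{1}{s(f)^2\,|f|}.
\]
In the first formula $e$ is the first edge such that $(e,v)$ has color $j$, and the value is $0$ if there is none.
Both $\phi^\tau_{j,p}$ and $\Psi_j(\tau)$ are determined by the class $V_j$.
The quantity $s(e)^p/|e|$ is decreasing in $|e|$ for $p\leq3$.
Since $|e|=k\,s(e)^8$,
\begin{equation}\label{eq:norm}
  \phi^\tau_{j,2}(v)\leq\phi^\tau_{j,3}(v)\leq\frac1k,\qquad\|\phi^\tau_{j,3}\|^2\leq\frac{\Psi_j(\tau)}{k}.
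\end{equation}

A \emph{path} $w$ consists of a coloring $\tau_0$ and a sequence of vertices $v_1,\dots,v_m$, where $m\geq0$.
The coloring $\tau_a$ is obtained from $\tau_{a-1}$ by adding $1$ to the color of $v_a$.
We require that $v_a$ lies in a monochromatic edge of $\tau_{a-1}$, and call the first such edge $e_a$ the \emph{trigger} of this move.
The \emph{size} of the path is $\|w\|=\sum_ah(e_a)\geq m$.

The path \emph{occurs} if $\sigma=\tau_0$ and there are $t_1<\dots<t_m$ with $u_{t_a}=v_a$ and $x_{t_a}\leq s(e_a)/|e_a|$ for all $a$.
The moves made by the procedure up to any moment form an occurring path, but other paths may occur as well.
A union bound over the times gives
\begin{equation}\label{eq:path}
  \prob[w\text{ occurs}]\leq r^{-n}\,\frac{T^m}{m!}\prod_{a=1}^m\frac{s(e_a)}{|e_a|}.
\end{equation}
We count paths backwards from $\tau_m$.
This is possible because $\tau_a$ and $v_a$ determine $\tau_{a-1}$ and $e_a$.
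Namely, $e_a$ is the first edge $e$ such that $(e,v_a)$ has color $\tau_a(v_a)-1$ in $\tau_a$.

A path is \emph{light} if $\Psi_j(\tau_{a-1})\leq Q$ whenever move $a$ takes a vertex out of the class $V_j$.
Then also $\Psi_j(\tau_a)\leq Q$.
We fix the constants
\[
  \gamma=\eul^{-5},\qquad\epsilon=\eul^{-14}.
\]

\begin{prop}\label{prop:short}
If $\alpha_1$ is small enough, the following holds with probability $1-o(1)$.
Let $w$ be an occurring light path, and let $(e,v)$ have color $i$ in its last coloring.
If $j\neq i$, $0\leq a\leq m$ and $\Psi_j(\tau_a)\leq Q$, then
\[
  T\,\phi^{\tau_a}_{j,3}(e)\leq\epsilon\,\frac{\|w\|+\ln|e|}{\ln k}.
\]
\end{prop}

\begin{proof}
We have $k^{-2h(f)}s(f)/|f|\leq 1/(k\,s(f)^2|f|)$ for every edge $f$.
Summing \eqref{eq:path} backwards over the light paths which end in a given coloring, we get
\[
  \sum_w k^{-2\|w\|}\,\prob[w\text{ occurs}]\leq r^{-n}\sum_{m\geq0}\frac{(TrQ/k)^m}{m!}\leq2r^{-n}.
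\]
So, for any set $\mathcal{T}$ of colorings, an occurring light path of size at most $M$ ends in $\mathcal{T}$ with probability at most $2k^{2M}\,\prob[\sigma\in\mathcal{T}]$.

For an integer $M\geq\ln k$ put $y=\epsilon M/(4T\ln k)$.
Let $\mathcal{T}_M$ be the set of colorings $\tau$ for which there are colors $i\neq j$ and an edge $e$ with
\[
  \ln|e|\leq M,\qquad|e\setminus V_i|\leq M+1,\qquad\Psi_j(\tau)\leq Q,\qquad\phi^\tau_{j,3}(e)\geq2y.
\]
For given $i,j$ we use Observation \ref{obs:balance} with any third color $i'$ and with $b=Q/k$.
We take $\xi=\phi^\tau_{j,3}$ if $\Psi_j(\tau)\leq Q$, and $\xi=0$ otherwise.
By \eqref{eq:norm}, an edge as above has $\xi(e\setminus V_i)\leq(M+1)/k\leq y/2$, and so $\Delta(e)\geq y$.
For small $\alpha_1$ we have $\eta=\exp(-y^2k/(8Q))\leq\exp(-5M^2)$.
An edge $e$ has at most $(r|e|)^{M+1}$ colorings with $|e\setminus V_i|\leq M+1$.
Since $q\leq k\leq\eul^M$,
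\[
  \prob[\sigma\in\mathcal{T}_M]\leq r^2\big(1+q\,(r\eul^M)^{M+1}\big)\,\eta\leq\exp(-3M^2).
\]
The sum of $2k^{2M}\exp(-3M^2)$ over $M\geq\ln k$ is $o(1)$.
Hence, with probability $1-o(1)$, there is no $M$ for which an occurring light path of size at most $M$ ends in $\mathcal{T}_M$.
If the stated inequality failed, the first $a$ moves of $w$ would form such a path for $M=\lceil\|w\|+\ln|e|\rceil$.
\end{proof}

\subsection{Witnesses}

Proposition \ref{prop:short} is useful only for short paths, and the procedure may make many moves.
As in Observation \ref{obs:jam}, we sample a few vertices of an edge and keep only the moves which matter for the sample.

Let $(e,v)$ be a pointed edge, let $i\neq j$ be colors, and let $\ell\geq0$.
A \emph{marked path} for these data consists of a path $w$, an index $a^*\in\{0,\dots,m\}$ and \emph{marks} $z_1,\dots,z_\ell\in e$, such that
\begin{itemize}
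\item $(e,v)$ has color $i$ in $\tau_m$;
\item each $z_b$ is the head of a pointed edge of color $j$ in $\tau_{a^*}$.
\end{itemize}
Let $f_b$ be the first edge such that $(f_b,z_b)$ has color $j$ in $\tau_{a^*}$.
The \emph{value} of the marked path is
\[
  \prod_{b=1}^\ell T\,\phi^{\tau_{a^*}}_{j,2}(z_b)=\prod_{b=1}^\ell \frac{T\,s(f_b)^2}{|f_b|}.
\]
The marked path is \emph{reduced} if every $v_a$ lies in $e-v$, or in a trigger $e_{a'}$ with $a'>a$, or, in the case $a\leq a^*$, in some $f_b-z_b$.

\begin{observation}\label{obs:reduce}
From every occurring marked path one can delete moves so as to obtain an occurring reduced marked path with the same marks and at least the same value.
\end{observation}

\begin{proof}
Suppose that move $a$ violates the condition.
Delete it, and decrease $a^*$ by one if $a\leq a^*$.
The later colorings change only at $v_a$.
No later trigger contains $v_a$, so all of them are still monochromatic when they are needed.
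The new triggers are therefore no larger than the old ones, and the shorter path occurs.
The tail $e-v$ at the end and the tails $f_b-z_b$ at the marked index keep their colors, so the value does not decrease.
Repeat as long as possible.
\end{proof}

A reduced marked path is a \emph{witness} if it satisfies the following conditions, where $y=\epsilon(\|w\|+\ln|e|)/\ln k$.
\begin{enumerate}[label=(W\arabic*)]
\item If the trigger $e_{a'}$ has color $c$ in $\tau_{a'-1}$, then $T\phi^{\tau_a}_{c-1,2}(e_{a'})\leq\gamma h(e_{a'})$ for all $a<a'$.
\item $T\phi^{\tau_a}_{j-1,2}(f_b)\leq\gamma h(f_b)$ for all $b$ and all $a\leq a^*$.
\item $T\phi^{\tau_a}_{i-1,3}(e)\leq y$ for all $a$, and $T\phi^{\tau_{a^*}}_{j,3}(e)\leq y$.
\end{enumerate}
Let $Z_\ell(e,v,i,j)$ be the total value of the occurring witnesses.

\begin{prop}\label{prop:count}
For $0\leq\ell\leq2\ln|e|$ we have
\[
  \expt Z_\ell(e,v,i,j)=O\Big(s(e)\,r^{1-|e|}\,\big(\eul^{-4}\gamma h(e)\big)^\ell\Big).
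\]
\end{prop}

\begin{proof}
Consider the witnesses with $m$ moves and with $\lceil\|w\|+\sum_bh(f_b)\rceil=M$.
Put $y_M=\epsilon(M+\ln|e|)/\ln k$.
By \eqref{eq:sh},
\[
  \prod_as(e_a)\prod_bs(f_b)\geq\eul^{5(M-1)-5m-5\ell}.
\]
Together with \eqref{eq:path}, this shows that their contribution to $\expt Z_\ell$ is at most
\begin{equation}\label{eq:count}
  \eul^{5-5M}\,\frac{\eul^{5m+5\ell}}{m!}\;r^{-n}\sum\ \prod_{a=1}^m\frac{T\,s(e_a)^2}{|e_a|}\ \prod_{b=1}^\ell\frac{T\,s(f_b)^3}{|f_b|}.
\end{equation}

We estimate the sum by building the witness backwards.
There are $r^{n-|e|+1}$ choices of $\tau_m$ and at most $M+1$ choices of $a^*$.
We then choose $v_m,v_{m-1},\dots,v_1$, and we choose the marks when we reach $\tau_{a^*}$.
Only partial choices which extend to a witness of the kind under consideration are kept.
By (W3), the sum over each mark is at most $y_M$.

Consider the choice of $v_a$, when $\tau_a$ is known.
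Call the following edges \emph{active}: the edge $e$ with color $i$, the later triggers with their colors, and, if $a\leq a^*$, the edges $f_b$ with color $j$.
We claim that $v_a$ lies in an active edge of color $c=\tau_a(v_a)$.
If $v_a$ is moved again, take the trigger of its next move.
Otherwise its color no longer changes, and the claim follows because the path is reduced.
Now $s(e_a)^2/|e_a|=\phi^{\tau_a}_{c-1,2}(v_a)$.
By (W1)--(W3), the sum over $v_a$ is therefore at most $y_M+\gamma M$.

Summing \eqref{eq:count} over $m$ and $M$, and using $\eul^5\gamma=1$, we obtain
\[
  \expt Z_\ell\leq r^{1-|e|}\sum_{M\geq0}(M+1)\,\eul^{5-5M}\exp\big(\eul^5y_M+M\big)\,(\eul^5y_M)^\ell.
\]
For large $k$ we have $\eul^5y_M\leq M/2+h(e)$, and $\eul^{h(e)}\leq\eul\,s(e)$ by \eqref{eq:sh}.
Moreover $y_M=\epsilon h(e)(1+M/\ln|e|)$, so $y_M^\ell\leq(\epsilon h(e))^\ell\eul^{2M}$.
The series $\sum_M(M+1)\eul^{-3M/2}$ converges, and $\eul^5\epsilon=\eul^{-4}\gamma$.
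\end{proof}

\subsection{Analysis}

Put $\ell(e)=\lceil\ln|e|\rceil$.
Let $\mathcal{G}$ be the event that the conclusion of Proposition \ref{prop:short} holds and that
\begin{enumerate}[label=(G\arabic*)]
\item $\Psi_j(\sigma)\leq Q$ for all $j$;
\item $\sum_{(e,v)}Z_0(e,v,i,i-1)/(s(e)^2|e|)\leq Q$ for all $i$;
\item $Z_{\ell(e)}(e,v,i,j)\leq(\gamma h(e))^{\ell(e)}$ for all $(e,v)$ and all $i\neq j$.
\end{enumerate}
We have $\expt\Psi_j(\sigma)\leq q$.
By Markov's inequality and Proposition \ref{prop:count}, (G1) and (G2) fail with probability $O(q/Q)=O(\alpha_1)$.
Likewise (G3) fails with probability $O\big(\sum_e s(e)|e|^{-3}r^{1-|e|}\big)=o(1)$.
Thus $\prob[\mathcal{G}]\geq0.9$ when $\alpha_1$ is small.

A color $i$ is \emph{calm} for a path if $\Psi_i(\tau_m)\leq Q$ and every $(e,v)$ of color $i$ in $\tau_m$ satisfies
\[
  T\,\phi^{\tau_a}_{i-1,2}(e)\leq\gamma h(e)\qquad\text{for all }0\leq a\leq m.
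\]

\begin{observation}\label{obs:calm}
On $\mathcal{G}$, every color is calm for every occurring path.
\end{observation}

\begin{proof}
For the path without moves this follows from (G1) and Proposition \ref{prop:short}.
Suppose that $w$ is a counterexample with the fewest moves, and that its last move changes color $c$ to $c+1$.
This move shrinks $V_c$, and it does not change $V_{c-1}$ because $r\geq3$.
So $c$ is calm for $w$.
Going around the cycle of colors, we find a color $i$ which is not calm for $w$ such that $i-1$ is calm.

Let $(e,v)$ have color $i$ in $\tau_m$.
Mark $w$ in any way with $j=i-1$, and reduce it by Observation \ref{obs:reduce} to a marked path $w'$.
We claim that $w'$ is a witness.
Its proper initial segments have fewer than $m$ moves, so all colors are calm for them.
This gives (W1) and shows that $w'$ is light.
The color $i-1$ is also calm for $w'$ itself, which is either $w$ or shorter.
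This gives (W2), and Proposition \ref{prop:short} then gives (W3).

Taking no marks, we see that $Z_0(e,v,i,i-1)\geq1$ for every such $(e,v)$.
Hence $\Psi_i(\tau_m)\leq Q$ by (G2).
Next fix $a$, take $a^*=a$, and sum over all sequences of $\ell(e)$ marks.
Different sequences give different witnesses, so by (G3)
\begin{equation}\label{eq:moment}
  \big(T\,\phi^{\tau_a}_{j,2}(e)\big)^{\ell(e)}\leq Z_{\ell(e)}(e,v,i,j)\leq\big(\gamma h(e)\big)^{\ell(e)}.
\end{equation}
Thus $i$ is calm for $w$, a contradiction.
\end{proof}

\begin{observation}\label{obs:movable}
On $\mathcal{G}$, every coloring $\tau$ visited by the procedure has the following two properties.
First, $\Psi_j(\tau)\leq Q$ for all $j$.
Second, in every monochromatic edge $e$, of color $i$, at most $|e|/2$ vertices are heads of pointed edges of color $i+1$ and size at most $2|e|$.
\end{observation}

\begin{proof}
The coloring $\tau$ is the end of an occurring path, so the first property follows from Observation \ref{obs:calm}.
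By the same observation and Proposition \ref{prop:short}, every occurring reduced marked path is a witness.
So \eqref{eq:moment} also holds for $j=i+1$, and $T\phi^\tau_{i+1,2}(e)\leq\gamma h(e)$.
Each of the heads in question contributes at least $s(e)^2/(2|e|)$ to $\phi^\tau_{i+1,2}(e)$.
By \eqref{eq:sh}, their number is at most $2\gamma|e|\leq|e|/2$.
\end{proof}

It remains to show that the procedure finishes in time.
For integers $0\leq a\leq\log_2n$, say that an edge has \emph{rank} $a$ if $k2^a\leq|e|<k2^{a+1}$.
Divide the run into consecutive periods, where period $a$ has
\[
  N_a=\big\lceil4n\,2^{-a/8}\ln(k2^a)\big\rceil
\]
steps.
We fix $C_0$ so that $\sum_aN_a\leq Tn$.

Suppose that at the start of period $a$ there is no monochromatic edge of rank below $a$.
From then on, every newly created monochromatic edge has rank above $a$.
Assume that the two properties of Observation \ref{obs:movable} hold.
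A monochromatic edge $e$ of color $j$ contributes $s(e)^{-2}$ to $\Psi_j$, so there are at most $rQ\,2^{(a+1)/4}\leq k2^a$ monochromatic edges of rank $a$.
In each step, a given one of them has a vertex recolored with probability at least
\[
  \frac{|e|}{2n}\cdot\frac{s(e)}{|e|}\geq\frac{2^{a/8}}{2n}.
\]
Hence the probability that one of them survives the period, while the two properties keep holding, is at most $k2^a\cdot(k2^a)^{-2}$.
These probabilities add up to at most $2/k$.
So with probability at least $0.9-2/k$ no monochromatic edge is left after the last period, and no further moves are made.
This proves Proposition \ref{prop:nonuniform} and Theorem \ref{thm:nonuniform}.

\end{document}
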